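# Cabling without uniform thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Legendrian and transverse cables of an arbitrary knot type in the standard contact 3-sphere. We first show that a solid torus with convex boundary is universally tight unless its core is Lagrangian slice. It follows that the Thurston–Bennequin invariant of a cable can exceed the cabling framing only for $(-1,q)$-cables of Lagrangian slice knots. We then determine which cables have representatives that do not come from Legendrian representatives of the companion. Outside one specified set of slopes, this happens exactly when the cabling slope lies in a Farey interval attached to a solid torus that fits in no Legendrian neighborhood. This gives a converse to the cabling theorem of Etnyre and Honda. We also obtain sharp bounds on the braid index of a cable.

## 1. Introduction

In [EH2], Etnyre and Honda showed that Legendrian cables are governed by the solid tori around the companion knot. A knot type is *uniformly thick* if every such solid torus can be enlarged to a standard neighborhood of a maximal $tb$ Legendrian knot. For these knot types, Legendrian simplicity passes to all cables. In the other direction, a solid torus around the trefoil that cannot be enlarged led them to a transversely non-simple cable. This second phenomenon was pursued for iterated torus knots by LaFountain [La] and for positive torus knots by Etnyre, LaFountain and Tosun [ELT]. For general companions, Tosun [To] and Chakraborty, Etnyre and Min [CEM] treated sufficiently positive cables, and [CEM] also studies negative ones.

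Our goal is to drop all hypotheses on the companion. The main obstacle is that a solid torus might be built from layers of different signs. We show that this almost never happens, and the cables can then be analyzed for all knot types at once.

Throughout, the ambient manifold is $(S^3,\xi_{std})$, knots are oriented, and solid tori have convex boundary. The class $x\lambda+y\mu$ on the boundary of a solid torus is written $(x,y)$ and has *slope* $y/x$. This is the reciprocal of the convention in [EH2]. The slope of a solid torus is that of its dividing curves, and the solid torus is *minimal* if it has two of them. We write $W(K)$ for the set of slopes of solid tori representing $K$. It is a half-line in $\mathbb Q$ whose supremum is the contact width of $K$. The cable $K_{p,q}$ is the curve of class $(q,p)$, where $q\ge2$ and $\gcd(p,q)=1$.

### 1.1. Solid tori and Lagrangian disks

A knot type is *Lagrangian slice* if some Legendrian representative bounds a Lagrangian disk in $B^4$. Its maximal Thurston–Bennequin invariant $\overline{tb}$ and maximal self-linking number $\overline{sl}$ then both equal $-1$ [Ch], [Ru].

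**Theorem 1.1.** *Let $N$ be a solid torus representing $K$. If $N$ is not universally tight, then $K$ is Lagrangian slice and the slope of $N$ lies in $(-1,0)$.*

Yasui [Ya] found, for each $q\geq2$, nontrivial ribbon knots with $\overline{tb}(K_{-1,q})=-1$, which exceeds the cabling framing $-q$. McCullough [Mc] named such cables *Legendrian large* and related them to virtually overtwisted solid tori; see also [CEM]. The next theorem shows that all Legendrian large cables have this form.

**Theorem 1.2.** *If $K_{p,q}$ is represented by a solid torus of slope greater than $pq$, in particular if $\overline{tb}(K_{p,q})>pq$, then $K$ is Lagrangian slice and $p=-1$. For all other triples $(K,p,q)$,*
$$\overline{tb}(K_{p,q})=pq-\min\{\,|px-qy| \;:\; y/x\in W(K)\,\}.$$

The essential outside input for both theorems is the decomposition theorem for symplectic fillings of Christian and Menke [CM].

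### 1.2. Cablings and isolated tori

A Legendrian or transverse representative of $K_{p,q}$ is *standard* if it lies in a standard neighborhood of some Legendrian representative of $K$, as a $(p,q)$-cable of the core. Torus knots in such a neighborhood are classified [DG], so the standard representatives are the expected ones.

A minimal solid torus representing $K$ is *isolated* if it lies in no standard neighborhood of a Legendrian representative of $K$. Its slope $s$ is not an integer, so it has two Farey parents $s^-<s<s^+$. Define
$$\mathcal E(K)=\bigcup\,[s,s^+),$$
where $s$ runs over the slopes of isolated solid tori. Let $\Sigma(K)$ be the set of slopes of those solid tori that have more than two dividing curves and lie in no solid torus of larger slope. If $K$ is uniformly thick, neither set contains a cabling slope.

**Theorem 1.3.** *Let $K$ be any knot type and let $p/q\notin\Sigma(K)$. The following are equivalent:*

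1. *$p/q\notin\mathcal E(K)$.*
2. *Every Legendrian representative of $K_{p,q}$ is standard.*
3. *Every transverse representative of $K_{p,q}$ is standard.*

*If $s<p/q<s^+$ for the slope $s$ of an isolated solid torus, then (2) and (3) fail whether or not $p/q$ lies in $\Sigma(K)$.*

The intervals $[s,s^+)$ generalize the intervals of influence found for torus knots in [ELT]. Propositions 3.1 and 5.2 say more. The nonstandard cables are stabilizations of curves on isolated tori, and, outside the Lagrangian slice case, a suitable transverse cable remembers the isolated torus it came from.

### 1.3. New phenomena

The largest self-linking number of a standard cable is $pq-p+q\,\overline{sl}(K)$. Define $\delta(K,p,q)\ge0$ by
$$\overline{sl}(K_{p,q})=pq-p+q\,\overline{sl}(K)+2\,\delta(K,p,q).$$
We will see that $\delta=0$ if $p>0$ and the Bennequin inequality is sharp for $K$.

**Theorem 1.4.**

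1. *If $K$ has an isolated solid torus of slope $s$, then for every $p/q\in(s,s^+)$, either $K_{p,q}$ is not transversely simple or $\delta(K,p,q)>0$.*
2. *Suppose $K$ is transversely simple and $p/q\notin\Sigma(K)$. Then $K_{p,q}$ is transversely simple with $\delta(K,p,q)=0$ if and only if $p/q\notin\mathcal E(K)$.*

LaFountain [La] conjectured that a nontrivial knot that is not uniformly thick has transversely non-simple cables. Theorem 1.4 does not prove this as stated. It identifies isolated tori as the relevant failure of uniform thickness, and $\delta>0$ as the only alternative to non-simplicity. That alternative has a classical meaning in terms of the braid index $b$. Let $\bar K$ denote the mirror of $K$.

**Theorem 1.5.** *For every knot type $K$,*
$$b(K_{p,q})=q\,b(K)-\delta(K,p,q)-\delta(\bar K,-p,q),$$
*and*
$$q\,\bigl(b(K)-1\bigr)+1\le b(K_{p,q})\le q\,b(K).$$
*The upper bound is attained whenever $p/q\notin\mathcal E(K)$ and $-p/q\notin\mathcal E(\bar K)$. For each $q$, the lower bound is attained by a nontrivial knot.*

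The equality $b(K_{p,q})=q\,b(K)$ is asserted for all nontrivial knots in [Wi]. The last statement of Theorem 1.5 is incompatible with it. The conflict rests only on Yasui's examples and the generalized Jones conjecture, proved in [DP] and [LM]. We do not know whether it has been noticed before, and we make no use of [Wi].

Two things are left open. We do not determine the isolated tori of a given knot. We also do not settle the slopes in $\Sigma(K)$ that lie in none of the open intervals $(s,s^+)$.

Section 3 reduces cables to solid tori. Theorems 1.1 and 1.2 are proved in Section 4, which is independent of Section 3. Theorem 1.3 is completed in Section 5, and Theorems 1.4 and 1.5 are proved in Section 6.

## 2. Preliminaries

We assume familiarity with convex surfaces as used in [EH1] and [EH2]. Inclusions of solid tori are always concentric. A *copy* of a solid torus is its image under a contact isotopy of $S^3$.

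### 2.1. Slopes and layers

We use the following parts of the classification in [Gi1], [H1] and [H4].

**(T1)** The slopes of the solid tori inside $N$ are the rational numbers at most the slope of $N$. If $N'\subset N$ and $N'$ is minimal, every intermediate slope, including the two extremes, is realized by a minimal solid torus between them. If $N$ lies in a solid torus of larger slope, there is a minimal solid torus between the two with the same slope as $N$.

**(T2)** A bypass attachment either preserves the slope, or joins two minimal tori by a basic slice.

**(T3)** A minimal solid torus of integer slope $m$ is a standard neighborhood $N(L)$ of a Legendrian knot with $tb(L)=m$. A minimal solid torus of non-integer slope $s$ contains nested minimal tori of slopes $s^-,(s^-)^-,\dots,\lfloor s\rfloor$, separated by basic slices. The last of these is $N(L)$ for a Legendrian knot $L$, the *Legendrian core*. The solid torus is universally tight if and only if these slices all have the same sign.

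**(T4)** If two nested solid tori have the same slope and one of them is minimal, the layer between them is invariant under a circle action with orbits parallel to the dividing curves. It is described by a dividing set on the base annulus. The fibers over this dividing set are Legendrian, and those on the boundary are the Legendrian divides.

For vectors $u=(x,y)$ and $u'=(x',y')$, put $u\cdot u'=xy'-yx'$. A slope is identified with its primitive vector $v$ with $x>0$. For a non-integer slope, the vectors of its Farey parents satisfy $v=v^-+v^+$. If $s^-$ is not an integer, then $(s^-)^+\ge s^+$.

Fix the cabling class $c=(q,p)$ and write
$$\langle u\rangle=u\cdot c=px-qy.$$
This is positive exactly when the slope of $u$ is less than $p/q$.

**Lemma 2.1.** *Let $s$ be a non-integer slope with vector $v$.*

1. *$\langle v^-\rangle>\langle v\rangle$ if and only if $p/q<s^+$.*
2. *If $s\le p/q<s^+$, then $\langle v'\rangle>\langle v\rangle$ for every slope $s'<s$.*

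*Proof.* The first statement follows from $\langle v\rangle=\langle v^-\rangle+\langle v^+\rangle$. For the second, write $c=\alpha v+\beta v^+$ with $\alpha\ge1$ and $\beta\ge0$. Then $\langle v\rangle=\beta$ and $\langle v^+\rangle=-\alpha$. A smaller slope has vector $v'=Av-Bv^+$ with $A,B\ge1$. Hence $\langle v'\rangle=A\beta+B\alpha>\beta$. ∎

### 2.2. Computations of $tb$ and $r$

A Legendrian curve on $\partial N$ is *efficient* if it meets the dividing set minimally in its isotopy class. We may take such a curve to be a ruling curve or a divide. The rotation numbers of efficient curves define a linear function $\rho_N$ on $H_1(\partial N)$; see [EH2, Lemma 2.2]. On the meridian, $\rho_N(\mu)=\chi(D_+)-\chi(D_-)$ for a convex meridional disk $D$. For $N=N(L)$ we have $\rho_N(\lambda)=r(L)$ and $\rho_N(\mu)=0$.

If $N'\subset N$ bound a basic slice and have vectors $v'$ and $v$, then
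$$\rho_N(u)-\rho_{N'}(u)=\pm\,(v-v')\cdot u. \tag{2.1}$$
We take this sign to be the sign of the slice. With this convention, $N(L)\setminus N(S_\pm L)$ has sign $\pm$. Complex conjugation of $S^3$ preserves knot types and reverses all signs.

Suppose $N$ has $2n$ dividing curves with vector $v$. An efficient curve of class $c$ has $tb=pq-n|\langle v\rangle|$. Its positive transverse push-off therefore has self-linking number
$$F(N)=pq-n|\langle v\rangle|-\rho_N(c).$$
Removing bigons with the dividing set shows that any Legendrian curve $\Lambda\subset\partial N$ of class $c$ is a stabilization of an efficient one. Writing $sl(\Lambda)=tb(\Lambda)-r(\Lambda)$, we get
$$sl(\Lambda)\le F(N). \tag{2.2}$$
Conversely, every Legendrian cable with $tb\le pq$ lies on some convex $\partial N$.

If $tb(L)<p/q$, then
$$F(N(L))=pq-p+q\,sl(L). \tag{2.3}$$
If a basic slice $N\setminus N'$ has both slopes at most $p/q$, then (2.1) gives
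$$F(N)-F(N')=\begin{cases}0&\text{if the slice is negative,}\\ 2(\langle v'\rangle-\langle v\rangle)&\text{if it is positive.}\end{cases} \tag{2.4}$$

Finally, two Legendrian knots have transversely isotopic push-offs if and only if they have a common negative stabilization [EH1].

## 3. From solid tori to classification

**Proposition 3.1.** *A Legendrian representative of $K_{p,q}$ with $tb\le pq$ is a stabilization of an efficient curve on $\partial N$, where one of the following holds:*

1. *$N$ is minimal, and its slope is an integer less than $p/q$.*
2. *$N$ is minimal, and its slope $s$ is a non-integer with $s\le p/q<s^+$.*
3. *$N$ has slope $p/q$, has more than two dividing curves, and lies in no solid torus of larger slope.*

*If the representative is a cable inside $N(L)$, the same holds with all isotopies inside $N(L)$, and (3) does not occur.*

*Proof.* Destabilize until we reach a knot $\Lambda$ that either has $tb=pq$ or does not destabilize. Place it on a convex torus $\partial N$.

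Suppose $tb(\Lambda)=pq$. Then $N$ has slope $p/q$, and we may take $\Lambda$ to be a divide. If neither (2) nor (3) holds, (T1) gives minimal solid tori $N_1\subset N\subset N_2$ of slope $p/q$. By (T4), the layer $N_2\setminus N_1$ is circle invariant. It is nonrotative, so the dividing set on its base consists of two arcs crossing the annulus. The knot $\Lambda$ is a fiber over one of them. Sliding along that arc moves it to a divide on $\partial N_1$, and (2) holds.

Suppose $tb(\Lambda)<pq$. Then $\Lambda$ is efficient, and the slope of $N$ is not $p/q$. By the Imbalance Principle, no solid torus inside $N$ has a smaller value of $n|\langle v\rangle|$, since otherwise $\Lambda$ would destabilize. So $N$ is minimal, with slope $s<p/q$.

If neither (1) nor (2) holds, Lemma 2.1 gives $\langle v^-\rangle\le\langle v\rangle$, and equality must hold. Take a convex annulus from $\Lambda$ to a ruling curve on an inner torus of slope $s^-$. It has no boundary-parallel dividing arcs along $\Lambda$, and the same number of endpoints on its two sides. Hence all its arcs cross it, and $\Lambda$ is isotopic to that ruling curve. After finitely many repetitions we reach (1) or (2).

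The argument can be carried out inside any given $N(L)$. There (3) is impossible, because $N(L)$ has integer slope. ∎

**Lemma 3.2.** *Let $N$ be as in case (2) of Proposition 3.1, let $L$ be its Legendrian core, and put $m=tb(L)$. Then $m=\lfloor p/q\rfloor$ and*
$$0\le F(N)-F(N(L))\le2(p-qm).$$

*Proof.* We have $m<s\le p/q<s^+\le m+1$. Each non-integer slope $t$ in the sequence of (T3) satisfies $t\le p/q<t^+$. By Lemma 2.1, $\langle v\rangle$ decreases at each step outward from its initial value $p-qm$, and it stays nonnegative. Now sum (2.4) over the slices. ∎

**Lemma 3.3.** *The transverse $(p,q)$-cables inside $N(L)$ are determined by their self-linking numbers, up to transverse isotopy in $N(L)$. The largest self-linking number is $pq-p+q\,sl(L)$.*

*Proof.* The first statement is the classification of transverse torus knots in $J^1(S^1)$ by Ding and Geiges [DG]. By (2.3), the stated value is attained on $\partial N(S_-^kL)$ for large $k$.

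For the upper bound, apply Proposition 3.1 inside $N(L)$ to a Legendrian approximation with $tb\le pq$. In case (1), $N$ is a neighborhood of a stabilization of $L$, and (2.3) gives the bound.

In case (2), $N$ lies in $N(L')$, where $L'$ is $L$ or a stabilization of $L$ and $tb(L')=m+1$. The core of $N$ is $S_\pm L'$. All slices of $N$ have this same sign, because they subdivide a single basic slice. If the sign is negative, then $F(N)=pq-p+q\,sl(L')$. If it is positive, Lemma 3.2 gives
$$F(N)\le pq-p+q\,(sl(L')-2)+2(p-qm)<pq-p+q\,sl(L').$$
Since $sl(L')\le sl(L)$, the bound follows. ∎

*Proof of $(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem 1.3.* Let $p/q\notin\mathcal E(K)\cup\Sigma(K)$.

We first check that $\overline{tb}(K_{p,q})\le pq$. Otherwise, Theorem 1.2 shows that $K$ is Lagrangian slice and $p/q=-1/q$. Stabilizing to $tb=pq$ produces a solid torus of slope $-1/q$. A minimal solid torus of this slope is isolated, since $\overline{tb}(K)=-1$. This contradicts $p/q\notin\mathcal E(K)$.

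Now apply Proposition 3.1. Case (3) is excluded, and in the other two cases $N$ is not isolated. So every Legendrian representative is a stabilization of a standard one, and is therefore standard. Every transverse representative is a push-off of a Legendrian one, so it is standard as well. ∎

## 4. Verification of universal tightness

A convex torus with two dividing curves is *mixed* if it has basic slices of opposite signs on its two sides, with tight union. We use the following theorem.

**Theorem 4.1** (Christian–Menke [CM]). *Let $T$ be a mixed torus of slope $t$ in a closed contact 3-manifold with an exact filling $X$. Then there is a slope $e$, joined to $t$ by an edge of the Farey graph, with the following property. Cut along $T$ and glue in two tight solid tori with meridian $e$. The resulting contact manifold has an exact filling $X'$, and $X$ is recovered from $X'$ by attaching a round symplectic 1-handle along the Legendrian cores of the two new solid tori.*

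**Proposition 4.2.** *Let $N$ be a solid torus representing $K$ whose boundary is a mixed torus of slope $t$. Then either $t$ is an integer, or $K$ is Lagrangian slice and $t=-1/n$ for some $n\geq 2$.*

*Proof.* Apply Theorem 4.1 with $X=B^4$. The round handle is $S^1\times D^1\times D^2$. Its middle level $Q=S^1\times\{0\}\times D^2$ is a properly embedded solid torus in $B^4$, with boundary $\partial N$ and meridian $e$. It separates $B^4$ into pieces $X_1$ and $X_2$ with
$$\partial X_1=N\cup Q,\qquad \partial X_2=S^3_e(K).$$

With rational coefficients, the Mayer–Vietoris sequence gives $H_3(X_i)=0$ and $b_1(X_1)+b_1(X_2)=1$. If $\partial X_i$ is a rational homology sphere, then
$$H_1(X_i)\cong H_1(X_i,\partial X_i)\cong H^3(X_i)=0.$$
So one of the two boundaries has positive first Betti number. For $N\cup Q$ this means $e=\infty$, and for $S^3_e(K)$ it means $e=0$.

If $e=\infty$, then $t$ is an integer. Suppose $e=0$, so that $t=\pm1/n$. If $t>0$, then $N$ contains a convex torus of slope $0$. A divide on this torus bounds a disk in $N\cup Q$ with $tb=0$. This is impossible, because $N\cup Q$ is fillable and hence tight. So $t=-1/n$, and $n=1$ is again the integer case.

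It remains to find the Lagrangian disk. A round symplectic 1-handle decomposes into a Weinstein 1-handle and a Weinstein 2-handle attached along the connected sum of the two Legendrian cores [Av], [CM]. The cocore of the 2-handle is a Lagrangian disk. Its Legendrian boundary is smoothly isotopic to a curve of slope $e=0$ on $\partial N$, and so represents $K$. The completion of an exact filling of $(S^3,\xi_{std})$ is standard [Gr]. Therefore $K$ is Lagrangian slice. ∎

**Theorem 1.1.** *A solid torus representing $K$ is universally tight unless $K$ is Lagrangian slice and the slope lies in $(-1,0)$.*

*Proof.* Let $N_1\subset N$ be minimal with the same slope. By (T4), we can attach a nonrotative layer to $N$ abstractly so that the result is contactomorphic to $N_1$. So it suffices to treat minimal $N$.

If $N$ is not universally tight, two consecutive slices in (T3) have opposite signs. They meet along a mixed torus of non-integer slope. By Proposition 4.2, $K$ is Lagrangian slice and the slope of $N$ exceeds $-1$. That slope is less than $0$, since $\overline{tb}(K)=-1$. ∎

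Call the interval $(m,m+1)$ *pure* for $K$ unless $K$ is Lagrangian slice and $m=-1$. Proposition 4.2 shows that consecutive basic slices with slopes in the closure of a pure interval have the same sign.

A minimal solid torus with slope in a pure interval therefore has a well-defined *sign*. By (2.1), it is positive exactly when $\rho_N(\mu)=x-1$, and negative exactly when $\rho_N(\mu)=1-x$. Nested minimal solid tori with slopes in the same pure interval have the same sign.

**Theorem 1.2.** *If $K_{p,q}$ is represented by a solid torus of slope greater than $pq$, then $K$ is Lagrangian slice and $p=-1$. In all other cases the stated formula for $\overline{tb}(K_{p,q})$ holds.*

*Proof.* We produce a mixed torus of slope $p/q$, following [EH2, §4]. Shrink the given solid torus to a minimal one $N'$ of slope $pq+1/k$. Let $A$ be a convex cabling annulus whose boundary consists of ruling curves of slope $pq$ on $\partial N'$. Each boundary component of $A$ meets the dividing set twice.

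If the dividing arcs of $A$ were boundary-parallel, its core could be realized as a Legendrian curve with twisting $0$ relative to $A$. This curve would lie on the boundary of a solid torus of slope $pq$ containing $N'$, contrary to (T1). So both arcs cross $A$.

Let $R$ be the union of $N'$ with an invariant neighborhood $A\times[-\varepsilon,\varepsilon]$. It is a thickened torus parallel to the boundary of a solid torus representing $K$. Each component of $\partial R$ has two dividing curves, and each of these meets the class $c$ once. The core of $N'$ has a Legendrian representative with $tb=pq$, so $R$ contains a torus of slope $p/q$. Hence the inner and outer boundaries of $R$ have vectors $v_1$ and $v_2$ with $\langle v_1\rangle=1$ and $\langle v_2\rangle=-1$, and $R$ is a union of two basic slices meeting at slope $p/q$.

The efficient curves of class $c$ on $A\times\{\pm\varepsilon\}$ are Legendrian isotopic, so their rotation numbers agree. If the two slices had the same sign, (2.1) would make these numbers differ by $2$. So the middle torus is mixed. Since $p/q$ is not an integer, Proposition 4.2 shows that $K$ is Lagrangian slice and $p/q=-1/q$.

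In all other cases every Legendrian cable has $tb\le pq$, and so lies on a convex torus. The formula now follows from Section 2.2. ∎

## 5. Isolated tori and nonstandard cables

We will move a torus by bypass attachments, and must show that it never loses a given isolated torus inside it. The difficulty is that a solid torus with many dividing curves can contain different minimal solid tori of its own slope [H4]. The next lemma limits this ambiguity.

**Lemma 5.1.** *Let $N$ have slope $s$ in a pure interval $(m,m+1)$, and suppose it contains a positive minimal solid torus $N_1$ of slope $s$.*

1. *If $m<s'<s$, any two minimal solid tori of slope $s'$ inside $N$ are copies of each other.*
2. *If $s<p/q$ and $F(N)\ge F(N_1)$, every minimal solid torus of slope $s$ inside $N$ is a copy of $N_1$.*

*Proof.* A contactomorphism of $N$ that is the identity near the boundary extends to $S^3$, and the extension is contact isotopic to the identity [El]. So it suffices to compare tori up to such contactomorphisms.

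Let $v=(x,y)$ be the vector of $s$, so that $x\ge2$. Give $N$ the Seifert fibration with regular fiber $v$. Its base is a disk with one cone point of order $x$. A circle-invariant contact structure is determined by a dividing set on this base [Lu]. A single arc missing the cone point gives the two universally tight minimal solid tori of slope $s$, according to the sign of the region that contains the cone point.

By (T4), each minimal solid torus of slope $s$ in $N$ therefore identifies $N$ with a circle-invariant model. The dividing set $\Gamma$ of the model consists of $n$ arcs, and the cone point lies in a region $C$. The minimal torus is the preimage of a disk that contains the cone point and meets $\Gamma$ in one subarc of an arc bounding $C$. Up to contactomorphism, it is determined by the choice of this arc.

*The pair $(\Gamma,C)$ does not depend on the chosen minimal torus.* Pass to the $x$-fold cover of $N$. This is a circle-invariant tight structure on $D^2\times S^1$, whose dividing set is the lift of $\Gamma$ to the branched cover of the base. That dividing set is an invariant of the contact structure relative to the boundary [Gi2], [H2]. Since $x\ge2$, exactly one of its regions is invariant under the deck rotation, namely the lift of $C$. So the lifted dividing set determines both $\Gamma$ and $C$.

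*Proof of (1).* By (T1), a minimal torus of slope $s'$ lies inside a minimal torus of slope $s$. Within the latter it is unique up to contactomorphism, because all basic slices involved are positive.

The part of the model lying over $C$ is an open standard neighborhood of the transverse core, and it contains tori of every slope less than $s$. Fix one of slope $s'$. It lies over a compact disk in $C$. For each arc bounding $C$, the disk defining the corresponding minimal torus of slope $s$ can be chosen to contain this compact disk. So every minimal torus of slope $s'$ is equivalent to the fixed one.

*Proof of (2).* The lift of the base is a meridional disk for $N$. Since $\rho_{N_1}(\mu)=x-1$, the region $C$ is negative. Suppose the base has $1+i$ negative regions and $1+j$ positive regions, so that $n=1+i+j$. Then
$$\rho_N(\mu)=x(1+j)-(1+xi).$$
The difference $\rho_N-\rho_{N_1}$ vanishes on $v$, so it is a multiple of $u\mapsto v\cdot u$. Evaluating on $\mu$ shows that the multiple is $j-i$. Hence
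$$F(N)-F(N_1)=-(n-1)\langle v\rangle-(j-i)\langle v\rangle=-2j\langle v\rangle.$$
Since $\langle v\rangle>0$, the hypothesis forces $j=0$. Distinct arcs bounding $C$ are adjacent to distinct positive regions, so only one arc bounds $C$. The minimal torus of slope $s$ is therefore unique. ∎

**Proposition 5.2.** *Let $N_0$ be a positive isolated solid torus whose slope $s$ lies in a pure interval. Suppose that $s<p/q<s^+$, or that $p/q=s\notin\Sigma(K)$. Let $\tau$ be the transverse push-off of an efficient curve of class $c$ on $\partial N_0$.*

*If a solid torus representing $K$ contains a $(p,q)$-cable of its core that is transversely isotopic to $\tau$, then it contains a copy of $N_0$. In particular, $\tau$ is not standard, and $\tau$ determines $N_0$ among the positive isolated tori of slope $s$.*

*Proof.* Let $m=\lfloor s\rfloor$, and let $\mathcal S$ be the set of solid tori that contain a copy of $N_0$. Every member of $\mathcal S$ has slope less than $m+1$, by (T1) and because $N_0$ is isolated. Each member therefore contains a positive minimal torus of its own slope, and Lemma 5.1 applies to it.

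Let $M$ be a solid torus containing a cable isotopic to $\tau$. After negative stabilizations and a contact isotopy, there is a single Legendrian knot $\Lambda$ with the following properties:

- $tb(\Lambda)<pq$ and $sl(\Lambda)=F(N_0)$.
- $\Lambda$ lies on the boundary of a copy of $N_0$.
- $\Lambda$ lies on the boundary of a solid torus $N^*\subset M$.

The cabling annulus is unique up to isotopy, so these two tori are isotopic relative to $\Lambda$. By isotopy discretization [H3], as in [EH2, §6], they are joined by a sequence of convex tori through $\Lambda$ in which consecutive terms differ by a bypass attachment. By (2.2), every solid torus $N$ in this sequence satisfies $F(N)\ge F(N_0)$.

**Claim 5.3.** *If $N$ and $N'$ are consecutive terms and $N\in\mathcal S$, then $N'\in\mathcal S$.*

*Proof.* This is clear if $N'\supset N$, so suppose $N'\subset N$.

We first show that the slope of $N'$ is at least $s$. If not, then by (T2) both tori are minimal and bound a basic slice. Since the slope of $N$ lies in $(m,m+1)$, the slope of $N'$ is at least $m$, and the slice is positive. By (2.1), the number
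$$\kappa=\rho(c)-\langle v\rangle$$
is unchanged across positive slices, so it is the same for $N_0$, $N$ and $N'$. Let $v_0$ and $v'$ be the vectors of $N_0$ and $N'$. Lemma 2.1 gives
$$F(N')=pq-\kappa-2\langle v'\rangle<pq-\kappa-2\langle v_0\rangle=F(N_0),$$
a contradiction.

So $N'$ contains a minimal solid torus $N_0'$ of slope $s$. We check that it is a copy of $N_0$.

- If the slope of $N$ exceeds $s$, apply Lemma 5.1(1).
- If the slope of $N$ is $s$ and $s<p/q$, apply Lemma 5.1(2), using $F(N)\ge F(N_0)$.
- If the slope of $N$ is $s=p/q$, there is nothing to prove when $N$ is minimal. Otherwise $N$ lies in a solid torus of larger slope, because $s\notin\Sigma(K)$. That torus belongs to $\mathcal S$, and we apply Lemma 5.1(1) to it. ∎

It follows that $N^*\in\mathcal S$, so $M$ contains a copy of $N_0$. Taking $M=N(L)$ shows that $\tau$ is not standard. Finally, a minimal solid torus of slope $s$ that contains a copy of $N_0$ is itself a copy of $N_0$. This proves the last assertion. ∎

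*Completion of the proof of Theorem 1.3.* Let $N_0$ be isolated with slope $s$, and let $s\le p/q<s^+$. If $p/q=s$, assume that $s\notin\Sigma(K)$. We must find a nonstandard transverse cable; its Legendrian approximations are then nonstandard too.

If $s$ lies in a pure interval, apply complex conjugation if necessary to make $N_0$ positive, and use Proposition 5.2.

Otherwise $K$ is Lagrangian slice and $-1<s<0$. Let $L$ be the Legendrian core of $N_0$. It has $tb(L)=-1$, so $r(L)=0$ and $sl(L)=\overline{sl}(K)$. Let $N_1$ be the next torus outward from $N(L)$ in the sequence of (T3). After conjugation, the slice $N_1\setminus N(L)$ is positive. The slope $t$ of $N_1$ satisfies $t\le p/q<t^+$, so Lemma 2.1 and (2.4) give
$$F(N_1)>F(N(L))=pq-p+q\,\overline{sl}(K).$$
By Lemma 3.3, the push-off of an efficient curve on $\partial N_1$ is not standard. ∎

## 6. Non-transverse-simplicity and the braid index

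**Lemma 6.1.** *We have $0\le\delta(K,p,q)\le p-q\lfloor p/q\rfloor$. If $\delta(K,p,q)>0$, then $p/q\in\mathcal E(K)$ and $\lfloor p/q\rfloor\le\overline{tb}(K)$. If $p>0$ and $\overline{sl}(K)=2g(K)-1$, then $\delta(K,p,q)=0$.*

*Proof.* Lemma 3.3 gives $\delta\ge0$. Apply Proposition 3.1 to a Legendrian approximation, with $tb\le pq$, of a transverse cable of maximal self-linking number. In case (3), replace $N$ by a minimal solid torus of the same slope inside it, which does not change $F$. Thus $\overline{sl}(K_{p,q})=F(N)$ with $N$ as in case (1) or (2).

If $N$ is not isolated, Lemma 3.3 gives $\delta=0$. If it is isolated, we are in case (2), so $p/q\in\mathcal E(K)$. The Legendrian core of $N$ then has $tb=\lfloor p/q\rfloor$, and Lemma 3.2 with (2.3) gives the upper bound on $\delta$.

For $p>0$ we have $2g(K_{p,q})-1=pq-p+q(2g(K)-1)$. The last statement therefore follows from the Bennequin inequality. ∎

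*Proof of Theorem 1.4.* Suppose that $K_{p,q}$ has a nonstandard transverse representative and that $\delta=0$. Every odd integer up to $\overline{sl}(K_{p,q})$ is then the self-linking number of a standard representative. So $K_{p,q}$ is not transversely simple. With Theorem 1.3, this proves (1) and the "only if" part of (2).

Now let $K$ be transversely simple and let $p/q\notin\mathcal E(K)\cup\Sigma(K)$. Lemma 6.1 gives $\delta=0$. Fix a Legendrian knot $L_0$ with $sl(L_0)=\overline{sl}(K)$.

By Theorem 1.3, any transverse cable lies in some $N(L)$. By Lemma 3.3, it can be isotoped into $N(S_-^kL)$ for every $k$. Since $K$ is transversely simple, $S_-^kL$ is a stabilization of $L_0$ when $k$ is large. So every transverse cable can be isotoped into $N(L_0)$, where it is determined by its self-linking number. ∎

*Example.* The solid torus around the right-handed trefoil used in [EH2] has slope $1/2$ in our convention. It is isolated, and $(1/2)^+=1$. Take $p/q=2/3$. The positive version of this torus has a Legendrian core with $tb=0$ and $r=1$. Formulas (2.3) and (2.4) give $F=1+2=3$, while the standard maximum is $7$. We recover the two transverse $(2,3)$-cables with self-linking number $3$ found in [EH2].

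*Proof of Theorem 1.5.* The generalized Jones conjecture [DP], [LM] implies that, for every knot $J$,
$$-2\,b(J)=\overline{sl}(J)+\overline{sl}(\bar J).$$
The mirror of $K_{p,q}$ is $\bar K_{-p,q}$. Adding the two defining equations for $\delta$ gives the formula for $b(K_{p,q})$.

By Lemma 6.1, each correction term is at most $q-1$. If both were positive, we would have
$$-1=\lfloor p/q\rfloor+\lfloor-p/q\rfloor\le\overline{tb}(K)+\overline{tb}(\bar K)\le\overline{sl}(K)+\overline{sl}(\bar K)\le-2,$$
which is absurd. This proves both bounds. Lemma 6.1 also shows that both terms vanish when $p/q\notin\mathcal E(K)$ and $-p/q\notin\mathcal E(\bar K)$.

Finally, let $K$ be one of Yasui's nontrivial knots with $\overline{tb}(K_{-1,q})=-1$ [Ya]. It is Lagrangian slice by Theorem 1.2, so $\overline{sl}(K)=-1$. The standard cables then have self-linking number at most $1-2q$, whereas $\overline{sl}(K_{-1,q})\ge-1$. Hence $\delta(K,-1,q)=q-1$, and the lower bound is attained. ∎
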